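\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Hyp}[equation]{Hypothesis}
\newtheorem{Rem}[equation]{Remark}
\newtheorem{Exa}[equation]{Example}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ev}{ev}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
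\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bA}{\bar{\mathcal{A}}}
\newcommand{\bh}{\bar{\mathrm{h}}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\unit}{\mathbf{1}}

\begin{document}

\title[Residue fields of commutative ring spectra]{Residue fields and the nilpotence theorem\\ for commutative ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every prime of every commutative ring spectrum has a residue field of one of three classical kinds: an ordinary field, a Morava $K$-theory, or a shifted cyclic subgroup. These residue fields detect tensor-nilpotence, although those of the third kind are not monoidal.
\end{abstract}

\maketitle

\section{Introduction}

Three kinds of residue fields were in use long before tensor-triangular geometry had a name. Topology has the Morava $K$-theories, which detect nilpotence by the theorem of Devinatz, Hopkins and Smith~\cite{DHS,HS}. Algebraic geometry has the ordinary residue fields, which do the same by work of Hopkins, Neeman and Thomason~\cite{Tho}. Modular representation theory has shifted cyclic subgroups and $\pi$-points~\cite{FP07}. These classify thick ideals, but they do not respect tensor products, and they came without a nilpotence theorem; see~\cite[Rem.\,5.14]{Bal20}. Building on~\cite{BKS}, Balmer~\cite{Bal20} proved one nilpotence theorem for all rigid tensor-triangulated categories, by means of homological residue fields. The generality has a price. A homological residue field is an abelian category produced by Zorn's lemma, and its construction does not tell us whether the three old examples are typical or exceptional. We prove that, for commutative ring spectra, no other residue fields are needed.

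Let us call \emph{standard field} any of the following associative ring spectra, where $K$ denotes a perfect field:
\begin{itemize}
\item the periodic field $K[u^{\pm1}]$ with $|u|=2$, for $K$ of characteristic zero;
\item a $2$-periodic Morava $K$-theory $\kappa_n(K)$ of height $0<n<\infty$, for $K$ of characteristic~$p$;
\item the Tate construction $K^{tC_p}$, for $K$ of characteristic~$p$.
\end{itemize}
Perfect $K^{tC_p}$-modules form the stable module category of $K[t]/t^p$, which is the target of a $\pi$-point. Here is our main result.

\begin{Thm}\label{Thm:main}
Let $R$ be any commutative ring spectrum. For every prime $\cP$ of the category $\Perf(R)$ there are a standard field $\kappa(\cP)$ and a map of associative ring spectra $R\to\kappa(\cP)$, with the following properties.
\begin{enumerate}[\rm(a)]
\item A perfect $R$-module $X$ belongs to $\cP$ if and only if $\kappa(\cP)\otimes_RX=0$.
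\item Let $M$ be any $R$-module. If $f\in\pi_0M$ maps to zero in $\pi_0(\kappa(\cP)\otimes_RM)$ for every~$\cP$, then $f^{\otimes n}=0$ for some $n\geq1$. It is even enough that each $\kappa(\cP)$ kills some tensor power of~$f$.
\end{enumerate}
\end{Thm}

There is no hypothesis of noetherianity, connectivity or evenness. A morphism $X\to M$ with perfect source is covered by passing to its adjoint $R\to X^\vee\otimes M$.

Mathew~\cite{Mat} proved such a theorem for rational ring spectra under noetherian hypotheses. The Chromatic Nullstellensatz of Burklund, Schlank and Yuan~\cite{BSY} provides maps to Lubin--Tate theories $E_n(K)$ at every finite height. Barthel, Hyslop and Ramzi~\cite{BHR} realize homological primes by functors to abstractly constructed categories. They also show that homological and triangular primes can differ; see~\cite{Cou} for another example. For commutative ring spectra the two notions agree, by a theorem of Balmer and Ni~\cite{BN}, which follows Hyslop's work in the rational case~\cite{Hys}. With these results in hand, primes of finite height require little work.

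The difficulty lies at infinite height, that is, with $\Fp$-algebras, where Riedel~\cite{Rie} showed that the obvious analogue of~\cite{BSY} fails. Every nonzero commutative $\mathbb F_2$-algebra does map to a graded field, but for odd $p$ some nonzero algebras map to no nonzero commutative algebra with reduced homotopy ring. For every~$p$, maps to Nullstellensatzian algebras fail to detect nilpotence.

We proceed in two steps. The first is to find a substitute $\cE(K)$ for Lubin--Tate theory at infinite height. It is a completed union of localized cochain algebras of the Frobenius kernels of the additive group (Definition~\ref{Def:E}).

\begin{Thm}\label{Thm:points}
Every prime of $\Perf(R)$ is the kernel of base change along a map of commutative ring spectra $R\to E$, where $E$ is $K[u^{\pm1}]$, $E_n(K)$ or $\cE(K)$ for some perfect field~$K$.
\end{Thm}

The ring $\cE(K)$ has an associative map onto $K^{tC_p}$, and this gives part~(a) of Theorem~\ref{Thm:main}. Part~(b) does not follow formally, because base change along that map is not monoidal. The second step bridges the gap. We show in Theorem~\ref{Thm:local} that \emph{if $\kappa(\cP)$ kills~$f$ then the $p$-th tensor power of $f$ vanishes in the homological residue field at~$\cP$}. The same mechanism supplies the missing nilpotence theorem in representation theory.

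\begin{Thm}\label{Thm:pi}
Let $G$ be a finite group scheme over a field $k$ of characteristic~$p$ and let $f\colon k\to M$ be a morphism in $\Stab(kG)$. If $f$ vanishes along every $\pi$-point of~$G$ then $f$ is $\otimes$-nilpotent.
\end{Thm}

Several ideas in the proof are borrowed. That the right test ring should be cofree for power operations is the insight of~\cite{BSY} and of Rezk. The Frobenius kernels of $\Ga$ are the test objects of Suslin, Friedlander and Bendel~\cite{SFB}. Changing a coproduct in order to make a $\pi$-point monoidal goes back to Avrunin and Scott~\cite{AS}. A decomposition of free algebras close to the one in Lemma~\ref{Lem:free} appears in~\cite{Rie}. Steinberg modules of $\mathrm{SL}_2$ serve as splitting objects in~\cite{BEO} and, for the additive group, in~\cite{CF}.

Note that we use the results of \cite{HS}, \cite{BSY} and~\cite{BN}, and give no new proofs of them. Nor do we claim anything about arbitrary tensor-triangulated categories.

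\section{Background and notation}

\begin{Not}
The words `commutative' and `associative' mean $E_\infty$ and~$E_1$. A \emph{prime of~$R$} is a prime of $\Perf(R)$ in the sense of~\cite{Bal05}. The \emph{kernel} of $R\to R'$ is the class of perfect $X$ with $R'\otimes_RX=0$. Primes restrict along commutative maps. Each prime defines a homogeneous prime ideal
\[
\rho(\cP)=\langle\, a\in\pi_*R\text{ homogeneous}\mid \cone(a)\notin\cP\,\rangle,
\]
compatibly with restriction~\cite{Bal10}. We write $R\{e\}$ for the free commutative $R$-algebra on a class~$e$.
\end{Not}

\begin{Rem}\label{Rem:indep}
Every thick subcategory of $\Perf(R)$ is a radical $\otimes$-ideal. Hence the primes are the proper thick subcategories $\cP$ such that $\mathcal I\cap\mathcal J\subseteq\cP$ forces $\mathcal I\subseteq\cP$ or $\mathcal J\subseteq\cP$, for all thick $\mathcal I,\mathcal J$. So the primes, their restrictions and the map $\rho$ \emph{depend only on the underlying associative rings}.
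\end{Rem}

\begin{Hyp}\label{Hyp:T}
In this section $\cT$ is a rigidly-compactly generated tensor-triangulated category with exactly one homological prime over each prime of~$\cT^c$. This holds for $\cT=\Mod(R)$, for every commutative ring spectrum~$R$, by~\cite{BN}. It holds for $\cT=\Stab(kG)$ by~\cite[Ex.\,5.13]{Bal20}.
\end{Hyp}

\begin{Rem}\label{Rem:recall}
We recall what we need from~\cite{Bal20}. Write $Y\mapsto\hat Y$ for the restricted Yoneda functor to $\cT^c$-modules. Each prime $\cP$ has a homological residue field $\bh_\cP\colon\cT\to\bA_\cP$, obtained by composing with a Gabriel quotient. A morphism \emph{vanishes at~$\cP$} if $\bh_\cP$ sends it to zero.
\begin{enumerate}[(1)]
\item The functor $\bh_\cP$ is homological and monoidal, with kernel $\cP$ on compacts. All $\hat Y$ and all $\bh_\cP(Y)$ are flat. The category $\bA_\cP$ is locally coherent and its finitely presented part has no nontrivial Serre $\otimes$-ideal. Consequently, tensoring with a nonzero $\bh_\cP(Y)$ kills no nonzero finitely presented object, and no nonzero subobject of the unit.
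\item A morphism $\unit\to Y$ which vanishes at every $\cP$ is $\otimes$-nilpotent~\cite[Cor.\,4.7]{Bal20}.
\item A \emph{weak ring} is an object $W$ with a map $\eta_W\colon\unit\to W$ such that $W\otimes\eta_W$ is a split monomorphism. There is a pure-injective weak ring $W_\cP$ such that $\hat W_\cP\otimes-$ kills exactly the modules which die in~$\bA_\cP$~\cite[Rem.\,5.1]{Bal20}.
\item If $0$ is a prime, then a Serre $\otimes$-ideal of finitely presented modules which contains no nonzero $\hat X$ dies in $\bA_0$. This is~\cite[Lem.\,3.8]{Bal20} combined with Hypothesis~\ref{Hyp:T}.
\end{enumerate}
\end{Rem}

\begin{Def}
A nonzero weak ring $W$ is \emph{centered at~$\cP$} if $W\otimes X=0$ for all $X\in\cP$, and the coevaluation $W\to W\otimes X\otimes X^\vee$ is a split monomorphism for all compact $X\notin\cP$.
\end{Def}

The center is unique when it exists. If $W$ is centered at $\cP$ and $W'$ is a weak ring with $W\otimes W'\neq0$, then $W\otimes W'$ is centered at~$\cP$ as well.

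\begin{Lem}\label{Lem:center}
\begin{enumerate}[\rm(a)]
\item The weak ring $W_\cP$ is centered at~$\cP$. For every nonzero weak ring $W$ there is a prime $\cP$ with $W_\cP\otimes W\neq0$.
\item If $W$ and $W'$ are both centered at $\cP$ then $W\otimes W'\neq0$.
\item A map $f\colon\unit\to Y$ vanishes at $\cP$ if and only if $f\otimes\eta_W=0$ for some $W$ centered at~$\cP$. One can then take $W=W_\cP$.
\end{enumerate}
\end{Lem}

\begin{proof}
The numbers refer to Remark~\ref{Rem:recall}. By~(3), $W_\cP$ kills~$\cP$. For $X\notin\cP$, the kernel of $\hat\unit\to\hat X\otimes\hat X^\vee$ is killed by $\hat X$, so it dies in $\bA_\cP$ by~(1). Hence $W_\cP\to W_\cP\otimes X\otimes X^\vee$ is a pure monomorphism, and it splits by pure-injectivity. The unit of a nonzero weak ring $W$ is not nilpotent, so $\bh_\cP(W)\neq0$ for some $\cP$ by~(2). This proves~(a).

Let $W$ be centered at~$\cP$. Uniqueness of centers shows that the prime provided by~(a) is~$\cP$. So $\bh_\cP(W)\neq0$. This object kills the kernel of $\bh_\cP(\eta_W)$, so $\bh_\cP(\eta_W)$ is a monomorphism by~(1). By flatness it remains one after tensoring with $\bh_\cP(W')$ or $\bh_\cP(Y)$. This gives~(b) and the `if' part of~(c). Conversely, if $f$ vanishes at $\cP$ then $\hat f\otimes\hat W_\cP=0$ by~(3), so $f\otimes\eta_{W_\cP}=0$ since $\unit$ is compact.
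\end{proof}

\begin{Lem}\label{Lem:transfer}
Let $F\colon\cT\to\cT'$ be a coproduct-preserving tensor-triangulated functor between two categories as in Hypothesis~\ref{Hyp:T}, with right adjoint~$U$. Let $\cQ$ be a prime which restricts to~$\cP$. Then $U$ takes weak rings centered at $\cQ$ to weak rings centered at~$\cP$. A map $f\colon\unit\to Y$ vanishes at $\cP$ if and only if $F(f)$ vanishes at~$\cQ$.
\end{Lem}

\begin{proof}
The first claim follows from the projection formula. If $F(f)\otimes\eta_{W_\cQ}=0$ then $f\otimes\eta_{UW_\cQ}=0$, so $f$ vanishes at~$\cP$. Conversely, $W'=F(W_\cP)\otimes W_\cQ$ is nonzero, because $UW'\cong W_\cP\otimes UW_\cQ$ is nonzero by Lemma~\ref{Lem:center}\,(b). So $W'$ is centered at~$\cQ$, and $f\otimes\eta_{W_\cP}=0$ implies $F(f)\otimes\eta_{W'}=0$.
\end{proof}

\begin{Prop}\label{Prop:amalg}
Let $\cP$ be a prime of a commutative ring spectrum~$A$.
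\begin{enumerate}[\rm(a)]
\item Let $A'$ be a commutative $A$-algebra and $Z$ a perfect $A'$-module with $W_\cP\otimes_AZ\neq0$. Then some prime of $A'$ over $\cP$ does not contain~$Z$.
\item Let $\cP_1,\cP_2$ be primes over $\cP$ of commutative $A$-algebras $A_1,A_2$. Then some prime of $A_1\otimes_AA_2$ restricts to both $\cP_1$ and~$\cP_2$.
\end{enumerate}
\end{Prop}

We refer to~(b) as \emph{amalgamation over~$A$}.

\begin{proof}
In~(a), let $W=W_\cP\otimes_A(Z\otimes Z^\vee)$. In~(b), let $W=W_{\cP_1}\otimes_AW_{\cP_2}$ and $A'=A_1\otimes_AA_2$. In both cases $W$ is a nonzero weak ring over~$A'$, using Lemmas~\ref{Lem:transfer} and~\ref{Lem:center}\,(b) in the second. Choose $\cQ$ with $W_\cQ\otimes W\neq0$. This weak ring is centered at~$\cQ$. After restriction of scalars it is the product of $W_\cP$, respectively $W_{\cP_i}$, with another weak ring. By uniqueness of centers $\cQ$ has the required restrictions. In~(a) we have $Z\notin\cQ$ since $W_\cQ\otimes Z\neq0$.
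\end{proof}

\section{A cofree ring at infinite height}\label{sec:E}

Fix a prime~$p$. We model commutative $\Fp$-algebras by algebras over a cofibrant $E_\infty$ dg operad. Their homotopy groups carry the additive Dyer--Lashof operations $Q^i$ and $\beta Q^i$, for $i\in\mathbb Z$, of~\cite{May}. For $p=2$ one omits the $\beta Q^i$ and the classes $x_l$ throughout.

\begin{Not}
Consider the Hopf algebra
\[
\cO=\Fp[T^{1/p^\infty}]/(T),
\]
in which $T_l=T^{1/p^l}$ is primitive of \emph{weight} $p^{-l}$, for $l\geq1$. For $s\geq0$, the Hopf subalgebra $\cO_s$ generated by $T_{s+1}$ is the coordinate ring of the $(s+1)$-st Frobenius kernel of~$\Ga$. The cobar complex $C(\cO)$ comes from the cosimplicial commutative ring $\cO^{\otimes\bullet}$, so it is a weight-graded commutative $\Fp$-algebra. Its cohomology is well known~\cite[I.4]{Jan}:
\[
H^*C(\cO)=\Fp[y_0,y_1,\ldots]\otimes\Lambda(x_1,x_2,\ldots).
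\]
For $p$ odd, $x_l=[T_l]\in H^1$ and $y_{l-1}=\beta Q^0x_l\in H^2$. For $p=2$, $y_{l-1}=[T_l]\in H^1$. The cohomology of $C(\cO_s)$ is the subring generated by $y_0,\dots,y_s$ and $x_1,\dots,x_{s+1}$.

The operations multiply weights by~$p$, and $Q^0$ is induced by the Frobenius of~$\cO$; see~\cite[\S11]{May} and~\cite[\S1]{SFB}. With $y_{-1}=x_0=0$, we have
\begin{equation}\label{eq:ops}
Q^{-1}y_l=y_l^p,\qquad Q^0y_l=y_{l-1},\qquad Q^0x_l=x_{l-1},\qquad \beta Q^0x_l=y_{l-1}.
\end{equation}
All other operations on these generators vanish, by instability or for reasons of degree and weight.

The \emph{defect} of a class of cohomological degree $n$ and weight $w$ is $\delta=n/2-w$. For $p$ odd,
\begin{equation}\label{eq:defect}
\delta(y_l)=1-p^{-l}\qquad\text{and}\qquad\delta(x_l)=\tfrac12-p^{-l}.
\end{equation}
For $p=2$ we have $\delta(y_l)=(1-2^{-l})/2$.
\end{Not}

\begin{Def}\label{Def:E}
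For a $\mathbb Z[1/p]$-graded vector space~$M$, let $\mathsf H(M)\subseteq\prod_wM_w$ be the space of \emph{Hahn series}: those whose support contains no infinite strictly increasing sequence. The functor $\mathsf H$ is exact, and lax symmetric monoidal by convolution. Applied degreewise to complexes, it commutes with homology and turns graded algebras over a dg operad into algebras over that operad, and likewise for modules.

For an ordinary commutative $\Fp$-algebra $K$ we define commutative $K$-algebras
\[
\cE(K)=\mathsf H\big(K\otimes C(\cO)[y_0^{-1}]\big),\quad
\cE_s(K)=\mathsf H\big(K\otimes C(\cO_s)[y_0^{-1}]\big),\quad
\kappa(K)=\cE_0(K).
\]
They are functorial in~$K$, and there are commutative maps $\iota_s\colon\cE_s(K)\to\cE(K)$.
\end{Def}

\begin{Rem}\label{Rem:E}
The defects of the generators other than $y_0$ are positive, and they form at most two strictly increasing sequences. By Neumann's lemma~\cite{Neu}, the monomials of a given degree have a well-ordered set of defects, each attained finitely often. Thus $\pi_d\cE(K)$ consists of \emph{all} formal $K$-linear combinations of the monomials of degree $d$ in $y_0^{\pm1},y_1,\dots,x_1,\dots$. The same holds for $\cE_s(K)$, with its own generators.

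Setting all generators except $y_0$ to zero gives a ring homomorphism
\[
\ev\colon\pi_*\cE(K)\to K[y_0^{\pm1}].
\]
If $K$ is a field, its kernel $\gm$ is the unique maximal homogeneous ideal, by the geometric series.

The operations act on such sums weight by weight. Indeed, a cycle representing $\beta^\epsilon Q^ia$ is obtained by applying a fixed multilinear map to $a^{\otimes p}$. Each weight component of the result involves only finitely many components of~$a$, and for finite sums the claim is additivity.

For $s=0$ there is only one weight in each degree, so $\kappa(K)=K\otimes C(\cO_0)[y_0^{-1}]$. Let $K$ be a field. The algebra dual to $K\otimes\cO_0$ is $K[t]/t^p\cong KC_p$. Hence $\kappa(K)\simeq K^{tC_p}$ as an associative ring, and $\Perf(\kappa(K))\simeq\stab(K[t]/t^p)$. Its only prime is~$0$.
\end{Rem}

For the rest of this section $K$ is a perfect field.

\begin{Lem}\label{Lem:simple}
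For every nonzero $a\in\pi_d\cE(K)$, some composite of Dyer--Lashof operations, possibly empty, takes $a$ to a unit.
\end{Lem}

\begin{proof}
The operations keep distinct weights apart, and $\ev$ sees only one weight in each degree. So we may assume that $a$ has a single weight, and is therefore a polynomial. Let
\[
B_k=K[y_0^{\pm1},y_1,\dots,y_k]\otimes\Lambda(x_1,\dots,x_k),
\]
regarded as a quotient of the ring of all such polynomials. Then $a$ is nonzero in some~$B_k$, and $B_0=K[y_0^{\pm1}]$. It suffices to show that if $a$ is nonzero in $B_k$ with $k\geq1$, then some $\beta^\epsilon Q^ia$ is nonzero in~$B_{k-1}$.

Let $v$ be an even and $\omega$ an odd variable. By the Cartan formula, the assignment $a\mapsto\sum_i(Q^ia+\omega\,\beta Q^ia)v^{-i}$ is a ring homomorphism. By~\eqref{eq:ops} it induces
\[
\varphi\colon B_k\to\Lambda(\omega)\otimes B_{k-1}[v^{\pm1}],\qquad
y_l\mapsto y_l^pv+y_{l-1},\quad x_l\mapsto x_{l-1}+\omega y_{l-1},
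\]
which is the Frobenius on~$K$. Here $y_k=0$ in the target. We claim that $\varphi$ is injective.

The elements $\varphi(y_k),\dots,\varphi(y_1),v$ form a triangular change of variables in the ring $K[y_{k-1},\dots,y_0,v]$. Moreover $\varphi(y_0)=y_0^pv$ is a nonzero multiple of $v$ in that ring. So $\varphi(y_0),\dots,\varphi(y_k)$ are algebraically independent. Since $y_0$ is a unit, $\varphi(x_1),\dots,\varphi(x_k)$ is an invertible triangular change of the odd variables $\omega,x_1,\dots,x_{k-1}$. The claim follows.
\end{proof}

\begin{Rem}\label{Rem:gens}
Let $e$ have homological degree $d\in\{0,1\}$. We recall $\pi_*\Fp\{e\}$ from~\cite[I.4.1]{CLM}, in a convenient indexing. Let $p$ be odd. Starting from~$e$, apply $\beta^{\epsilon_1}Q^{i_1}$, then $\beta^{\epsilon_2}Q^{i_2}$, and so on up to $\beta^{\epsilon_k}Q^{i_k}$. Let $n_0=d,n_1,\dots,n_k$ be the successive degrees and put $b_j=2i_j-n_{j-1}$. Then
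\begin{equation}\label{eq:rec}
n_j=p\,n_{j-1}+(p-1)b_j-\epsilon_j,\qquad b_j\equiv n_{j-1}\pmod 2.
\end{equation}
The ring $\pi_*\Fp\{e\}$ is free graded-commutative on $e$ and those composites for which $b_{j+1}\leq b_j-\epsilon_j$ for $j<k$, and $b_k\geq1$. We call these classes the \emph{generators}. Note that if $x$ is a generator of odd degree $2m-1$ then $\beta Q^mx$ is a generator of even degree.

For $p=2$ put $b_j=i_j-n_{j-1}$, so that $n_j=2n_{j-1}+b_j$. The ring is polynomial on $e$ and the composites with $b_1\geq\dots\geq b_k\geq1$. In this case we call all generators \emph{even}.

Each generator $g$ defines an additive operation $a\mapsto g(a)$ on $\pi_d$ of commutative $\Fp$-algebras. For $g$ even, let $y_0^{m_g}$ be the power of $y_0$ with the same degree as~$g$.
\end{Rem}

\begin{Prop}[Cofreeness]\label{Prop:cofree}
Given a scalar $c_g\in K$ for each even generator~$g$, there is a unique $a\in\pi_d\cE(K)$ such that $\ev(g(a))=c_g\,y_0^{m_g}$ for all of them.
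\end{Prop}

\begin{proof}
For $g$ even of length~$k$, define $\theta_g(a)\in K$ by $\ev(g(a))=\theta_g(a)^{p^k}y_0^{m_g}$. The function $\theta_g$ is $K$-linear by the Cartan formula. We must show that $\theta=(\theta_g)_g$ is bijective.

If $\theta(a)=0$ then $\Fp\{e\}\to\cE(K)$, $e\mapsto a$, sends the augmentation ideal into~$\gm$. That ideal contains all iterated operations on~$e$, so $a=0$ by Lemma~\ref{Lem:simple}. Thus $\theta$ is injective.

The operation $g$ multiplies weights by $p^k$, and $\ev$ sees only defect zero. Hence $\theta_g(a)$ depends only on the component of $a$ of defect
\[
\delta_g=\tfrac12\,(p^{-k}n_k-d).
\]
So $\theta$ is a product, over all~$\delta$, of injective linear maps. It remains to see that there are as many even generators with $\delta_g=\delta$ as there are monomials of degree $d$ and defect~$\delta$, this number being finite.

Let $p$ be odd and put $b_{k+1}=0$. By~\eqref{eq:rec} we have $n_j\equiv b_j-\epsilon_j$ modulo~$2$. For an even generator we can therefore write $b_j-\epsilon_j-b_{j+1}=2a_j$ with integers $a_j\geq0$, for $1\leq j\leq k$. The condition $b_k\geq1$ becomes $(a_k,\epsilon_k)\neq(0,0)$. Conversely $b_j=\sum_{l\geq j}(2a_l+\epsilon_l)$. So the even generators correspond to the finitely supported sequences $(a_l,\epsilon_l)_{l\geq1}$ with $\sum\epsilon_l\equiv d$ modulo~$2$. These sequences also index the monomials $y_0^m\prod_{l\geq1}y_l^{a_l}x_l^{\epsilon_l}$ of degree~$d$. By~\eqref{eq:rec},
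\[
2\delta_g=\sum_jp^{-j}\big((p-1)b_j-\epsilon_j\big)
=\sum_l2a_l(1-p^{-l})+\sum_l\epsilon_l(1-2p^{-l}),
\]
and by~\eqref{eq:defect} this is twice the defect of the corresponding monomial. For $p=2$ put $a_j=b_j-b_{j+1}$. Then $2\delta_g=\sum_j2^{-j}b_j=\sum_la_l(1-2^{-l})$, with the same conclusion.
\end{proof}

\section{Primes and residue fields}

The ring $\cE(K)$ has a second commutative structure, which has no cofreeness property but whose primes are easier to see.

\begin{Not}\label{Not:flat}
Let $\cO^\flat=\Fp[T_1,T_2,\dots]/(T_1^p,T_2^p,\dots)$, with $T_l$ primitive of weight~$p^{-l}$. The monomials $\prod T_l^{c_l}$ with $0\leq c_l<p$ form a basis of both $\cO$ and~$\cO^\flat$. This identifies the two as graded coaugmented coalgebras, so their cobar complexes agree as dg algebras. Using $\cO^\flat$ in Definition~\ref{Def:E} therefore gives new commutative structures on the associative $K$-algebras $\cE(K)$ and $\cE_s(K)$, naturally in~$K$. We call them the \emph{$\flat$-structures}.

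Sending $T_l$ to zero for $l>s+1$ gives compatible retractions $r_s\colon\cE(K)\to\cE_s(K)$ of the~$\iota_s$. They are commutative for the $\flat$-structures, and in particular associative. Our residue map is
\[
r_0\colon\cE(K)\to\kappa(K).
\]
Unless we say otherwise, tensor products refer to the original structure.
\end{Not}

\begin{Prop}\label{Prop:closed}
Let $K\subseteq K'$ be fields of characteristic~$p$.
\begin{enumerate}[\rm(a)]
\item The kernel of $r_0\colon\cE(K)\to\kappa(K)$ is~$0$. This is a prime, and $\rho(0)=\gm$.
\item The ring $\cE(K)\otimes_KK'$ has exactly one prime over~$0$. It is the restriction of the prime $0$ of~$\cE(K')$.
\end{enumerate}
\end{Prop}

\begin{proof}
By Remark~\ref{Rem:indep} we may use the $\flat$-structures. The algebra $C(\cO_s)$ is then a tensor product of $s+1$ copies of $C(\cO_0)$, with rescaled weights. In each factor, the cone of the polynomial generator is an extension of at most two shifts of~$\Fp$, as a graded module. Applying~$\mathsf H$, we see that the Koszul object $\cE_s(K)/(y_1,\dots,y_s)$ lies in the thick subcategory of $\cE_s(K)$-modules generated by~$\kappa(K)$.

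Let $X$ be perfect with $r_0^*X=0$. Then $r_s^*X$ is killed by this Koszul object. The ring $\pi_*\cE_s(K)$ is graded-local and noetherian, so $r_s^*X=0$ by Nakayama's lemma. By Remark~\ref{Rem:E} we have $\cE(K)\simeq\lim_s\cE_s(K)$. Hence $X\simeq\lim_sr_s^*X=0$. So $0$ is the restriction of the unique prime of $\kappa(K)$. The ideal $\rho(0)$ is generated by the homogeneous non-units. This proves~(a).

By amalgamation over $\cE(K)$, a prime of $\cE(K)\otimes_KK'$ over $0$ lifts to the ring $\kappa(K)\otimes_KK'=\kappa(K')$. So it is the kernel of the map to $\kappa(K')$. That kernel does lie over~$0$. The map factors through $\cE(K')$, and~(b) follows from~(a).
\end{proof}

\begin{Rem}\label{Rem:char0}
For $K$ of characteristic zero we put $\cE(K)=\kappa(K)=K[u^{\pm1}]$, with $y_0=u^{-1}$ and $\ev$ the identity. The only generator of $\pi_*\mathbb Q\{e\}$ is~$e$. Then Lemma~\ref{Lem:simple} and Propositions~\ref{Prop:cofree} and~\ref{Prop:closed} hold trivially. In the next three statements $F$ is a prime field, $K$ is a perfect field over~$F$, and $e$ has degree $0$ or~$1$.
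\end{Rem}

\begin{Lem}\label{Lem:free}
If $\cQ$ is a prime of $F\{e\}$ and $\rho(\cQ)$ contains the augmentation ideal, then $\cQ$ is the kernel of the augmentation $F\{e\}\to F$.
\end{Lem}

\begin{proof}
Call an augmented commutative $F$-algebra $A$ \emph{good} if it has this property. By Remark~\ref{Rem:indep}, goodness depends only on the augmented associative algebra.

Suppose that the cone of some $y$ in the augmentation ideal lies in the thick subcategory generated by the $A$-module~$F$. Then $A$ is good. Indeed, $y\in\rho(\cQ)$ gives $W_\cQ\otimes_AF\neq0$, so $\cQ$ lifts to $F$ by Proposition~\ref{Prop:amalg}\,(a).

If $A_1$ and $A_2$ are good then so is $A_1\otimes A_2$. Indeed, amalgamation over $A_1$ lifts the given prime along $A_1\otimes A_2\to A_2$, and then goodness of $A_2$ applies. Goodness also passes to filtered colimits, since each perfect module is defined at a finite stage. So it suffices to write $F\{e\}$, as an associative algebra, as a tensor product of good algebras.

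The criterion above applies to $\mathbb Q\{e\}$ itself, with $y=e$ if $e$ is even and $y=0$ if $e$ is odd. It also applies to a polynomial dg algebra $\Fp[y]$ with zero differential, which is free as an associative algebra. For $p=2$, multiplication gives an associative equivalence $\bigotimes_g\mathbb F_2[g]\to\mathbb F_2\{e\}$ and we are done.

Let $p$ be odd. Let $D_m$ be the cobar complex, formed weight by weight, of the Hopf algebra $\Fp[\tau]/\tau^p$ with $\tau$ primitive of weight $1$ and degree~$2m$. It is a commutative algebra with homotopy $\Lambda(\xi)\otimes\Fp[\zeta]$. Here $\xi$ has weight $1$ and degree $2m-1$, while $\zeta$ has weight $p$ and degree $2mp-2$. It is good, by the criterion with $y=\zeta$.

Let $x$ have weight $1$ and degree $2m-1$. The algebra $\Fp\{x\}$ vanishes in weights $2,\dots,p-1$. In weight $p$ its lowest homotopy group is spanned by $\beta Q^mx$, in degree $2mp-2$. As an associative algebra, $D_m$ has one cell in each of the weights $1,\dots,p-1$. So there is a graded associative map $D_m\to\Fp\{x\}$ with $\xi\mapsto x$.

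We claim that it sends $\zeta$ to a nonzero multiple of $\beta Q^mx$. The bar construction of $\Fp\{x\}$ is the free commutative algebra on a class of degree~$2m$, whose weight $p$ part vanishes below degree~$2mp$. In the bar spectral sequence, the class $[\beta Q^mx]$ of degree $2mp-1$ must therefore be hit. The only possible source is $[x|\cdots|x]$, with $p$ entries. This is the image of $[\xi|\cdots|\xi]$, whose differential is a multiple of~$[\zeta]$. The claim follows.

Now take one $D_m$ for each odd generator $x$ of $\pi_*\Fp\{e\}$, and one $\Fp[g]$ for each even generator $g$ not of the form $\beta Q^mx$. Their tensor product maps to $\Fp\{e\}$ by multiplication, and this is an equivalence by Remark~\ref{Rem:gens}.
\end{proof}

\begin{Prop}\label{Prop:cell}
Let $\cQ$ be a prime of $A=\cE(K)\{e\}$ over the prime $0$ of $\cE(K)$. There are a perfect field $K'\supseteq K$ and a map of commutative $\cE(K)$-algebras $A\to\cE(K')$ with kernel~$\cQ$.
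\end{Prop}

\begin{proof}
For each even generator $g$ put $a_g=g(e)y_0^{-m_g}\in\pi_0A$. Let $S=K[t_g]$ be the ordinary polynomial ring with one variable for each such~$g$. The Koszul object on finitely many of the $t_g-a_g$ is a perfect module over $A\otimes_KS$, and it is nonzero and free over~$A$. By Proposition~\ref{Prop:amalg}\,(a) and compactness of the constructible topology, $A\otimes_KS$ has a prime $\cQ_1$ over $\cQ$ such that $\rho(\cQ_1)$ contains all the $t_g-a_g$.

By~\cite{Tho}, the restriction of $\cQ_1$ to $S$ is the kernel of a map $S\to K'$ to an algebraically closed field. Let $c_g$ be the image of~$t_g$. Amalgamation over $S$ gives a prime $\cQ_2$ of $A\otimes_KK'$ over~$\cQ$, with $a_g-c_g\in\rho(\cQ_2)$ for all~$g$. By Proposition~\ref{Prop:closed}\,(b) we can amalgamate $\cQ_2$, over $\cE(K)\otimes_KK'$, with the prime $0$ of~$\cE(K')$. We get a prime $\cQ_3$ of $\cE(K')\{e\}$ which lies over both $\cQ$ and~$0$. The ideal $\rho(\cQ_3)$ contains the $a_g-c_g$ and the maximal ideal of $\pi_*\cE(K')$.

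By Proposition~\ref{Prop:cofree} there is $a\in\pi_*\cE(K')$ with $\ev(g(a))=c_gy_0^{m_g}$ for all even~$g$. Put $e'=e-a$. Then $g(e')=g(e)-g(a)$ lies in $\rho(\cQ_3)$ for every even~$g$. It does so for odd $g$ as well, being nilpotent. By Lemma~\ref{Lem:free}, the restriction of $\cQ_3$ to $F\{e'\}$ is the kernel of the augmentation. Amalgamating once more, we lift $\cQ_3$ to
\[
\cE(K')\{e\}\otimes_{F\{e'\}}F\simeq\cE(K').
\]
This is an equivalence of $\cE(K')$-algebras and $\cQ_3$ lies over~$0$. So the lifted prime is~$0$.
\end{proof}

\begin{Prop}\label{Prop:F}
Every prime $\cP$ of a commutative $F$-algebra $R$ is the kernel of a commutative map $R\to\cE(K)$, for some perfect field~$K$.
\end{Prop}

\begin{proof}
By the small object argument, $R$ is the colimit of a continuous well-ordered sequence with $R_0=F$ and $R_{i+1}=R_i\otimes_{F\{z_i\}}F$, for classes $z_i\in\pi_*R_i$. Let $\cP_i$ be the restriction of $\cP$ to~$R_i$. We construct an increasing chain of perfect fields $K_i$ and compatible maps $R_i\to\cE(K_i)$ with kernel~$\cP_i$. Start with $K_0=F$.

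For the successor step, amalgamation gives a prime $\cQ$ of $A=\cE(K_i)\otimes_{R_i}R_{i+1}$ over $0$ and~$\cP_{i+1}$. In particular $A\neq0$. The image of $z_i$ in $\cE(K_i)$ dies in~$A$, along with all its iterated operations, so none of them is a unit. By Lemma~\ref{Lem:simple} this image is zero. Hence $A$ is a free commutative $\cE(K_i)$-algebra on one class. As $y_0$ is a unit, that class can be taken in degree $0$ or~$1$. Now Proposition~\ref{Prop:cell} gives the next map.

At a limit ordinal we take the union of the fields. Each perfect module is defined at an earlier stage, and the maps $\cE(K)\to\cE(K')$ have kernel $0$ by Proposition~\ref{Prop:closed}\,(b). So the induced map has the required kernel.
\end{proof}

\begin{Rem}\label{Rem:LT}
Let $0<n<\infty$ and fix a formal group of height $n$ over~$\Fp$. For a perfect $\Fp$-algebra~$A$, let $E_n(A)$ be its Lubin--Tate theory and put $\kappa_n(A)=E_n(A)/(p,u_1,\dots,u_{n-1})$. For a field~$K$, the module $\kappa_n(K)$ admits the structure of an associative $E_n(K)$-algebra~\cite{Ang}. Its homotopy is a graded field, and it detects perfect $E_n(K)$-modules by Nakayama's lemma. So $0$ is a prime of $E_n(K)$, and $\kappa_n(K)$ is a weak ring centered at~$0$.

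We use the following form of the Chromatic Nullstellensatz~\cite[Thm.\,5.1]{BSY}. Every $T(n)$-local commutative ring spectrum has a commutative map to $E_n(A)$, for some perfect $A$ of Krull dimension zero, such that base change detects $\otimes$-nilpotence of maps between compact $T(n)$-local modules.
\end{Rem}

\begin{proof}[Proof of Theorem~\ref{Thm:points}]
By~\cite{HS} and~\cite[\S9]{Bal10}, the restriction of $\cP$ to the sphere is the kernel of $\mathbb Q$, of~$\Fp$, or of $K(n)$ for some $p$ and some $0<n<\infty$. In the first two cases, amalgamation lifts $\cP$ to $R\otimes\mathbb Q$ or $R\otimes\Fp$, and Proposition~\ref{Prop:F} applies.

In the last case put $W=W_\cP$. As spectra, $W$ and $K(n)$ are weak rings with the same center, so $K(n)\otimes W\neq0$. Choose $R\to L_{T(n)}R\to E_n(A)$ as in Remark~\ref{Rem:LT}, and let $V$ be a finite spectrum of type~$n$. We claim that $V\otimes W\otimes_RE_n(A)\neq0$. Otherwise, by compactness, $\eta_W$ factors through a map $h\colon R\to Y$ with $Y$ perfect such that $V\otimes h$ dies over~$E_n(A)$. Then $V^{\otimes N}\otimes\eta_W^{\otimes N}$ is $T(n)$-locally zero for some~$N$. Tensoring with $W$ makes it a split monomorphism. So $V^{\otimes N}\otimes W$ is $T(n)$-acyclic, and hence $K(n)$-acyclic. This is a contradiction.

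The module $V\otimes E_n(\Fp)$ has homotopy of finite length, so it lies in the thick subcategory generated by~$\kappa_n(\Fp)$. Therefore $W\otimes_R\kappa_n(A)\neq0$. The ring $A$ is von Neumann regular, and $\pi_0E_n(A)$ has the same idempotents as~$A$. Inverting the idempotents outside a maximal ideal of $A$ turns $\kappa_n(A)$ into $\kappa_n(K)$, where $K$ is the residue field. A nonzero module has a nonzero stalk, so $W\otimes_R\kappa_n(K)\neq0$ for one such~$K$. This weak ring is centered both at $\cP$ and at the kernel of $R\to E_n(K)$. The two primes are therefore equal.
\end{proof}

\begin{Def}\label{Def:residue}
For each prime $\cP$ of $R$ choose $R\to E$ as in Theorem~\ref{Thm:points}. The \emph{residue field} $R\to\kappa(\cP)$ is its composite with the identity of $K[u^{\pm1}]$, with $E_n(K)\to\kappa_n(K)$, or with $r_0\colon\cE(K)\to\kappa(K)\simeq K^{tC_p}$. In the last case we say that $\cP$ has \emph{infinite height}.
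\end{Def}

Each of these three maps has kernel~$0$. So we have proved Theorem~\ref{Thm:main}\,(a). We also obtain a short list of universal homological residue fields.

\begin{Cor}
The finitely presented part of the homological residue field of $R$ at $\cP$ has an exact faithful tensor functor to that of $E$ at~$0$.
\end{Cor}

\begin{proof}
Base change induces an exact tensor functor on finitely presented modules. Every such module is the image of $\hat f$ for a map $f\colon X\to Y$ of perfect modules. Apply Lemma~\ref{Lem:transfer} to the adjoint $\unit\to X^\vee\otimes Y$.
\end{proof}

\section{The Nilpotence Theorems}

We begin with a statement about finite subgroups of~$\Ga$. What matters is that its exponent does not depend on the subgroup.

\begin{Not}\label{Not:St}
Let $K$ be a field of characteristic $p$ and $H\subset\Ga=\Spec K[\tau]$ a finite subgroup scheme of order~$pq$, where $q$ is a power of~$p$. Let $V$ be the standard representation of $\mathrm{SL}_2\supset\Ga$. As a representation of~$\Ga$, we identify $\Sym^nV$ with the polynomials in $\tau$ of degree at most~$n$, under translation. In particular $\Sym^{pq-1}V=\cO(H)$ is a free $KH$-module. Let $\lambda_n\colon\Sym^nV\to K$ be the coefficient of~$\tau^n$, which is $\Ga$-equivariant. Let
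\[
\eta\colon K\to\St=\Sym^{q-1}V
\]
be the inclusion of the constants into the Steinberg module, which is self-dual.

The functional dual to $\tau^q$, in the basis $1,\dots,\tau^{pq-1}$, is an element $\partial\in KH$. It acts on $\cO(H)$ by the Hasse derivative
\[
\partial(\tau^{aq+b})=a\,\tau^{(a-1)q+b}\qquad(0\leq a<p,\ 0\leq b<q).
\]
The algebra $KH$ is a truncated polynomial algebra, with $\partial$ as one of its generators. So $t\mapsto\partial$ is a $\pi$-point. Moreover $\St=\ker(\partial)$ is coinduced from the trivial module of $K[\partial]/\partial^p$. By Shapiro's lemma, a map $f\colon K\to M$ in $\Stab(KH)$ vanishes along this $\pi$-point if and only if $f\otimes\eta=0$.
\end{Not}

\begin{Lem}\label{Lem:St}
Let $F$ be a tensor-triangulated functor from $\stab(KH)$ to a rigid tensor-triangulated category. If $f\colon\unit\to Y$ satisfies $f\otimes F(\eta)=0$, then $f^{\otimes p}\otimes F(\St)=0$.
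\end{Lem}

\begin{proof}
We first show that the fiber of $\eta$ factors through~$\lambda_q$. The map $\partial^{p-1}\colon\cO(H)\to\St$ is a surjection from a free module, and the preimage of the constants is $\Sym^{(p-1)q}V$. So the fiber of $\eta$ in $\stab(KH)$ is
\[
\partial^{p-1}=\lambda_q\circ\partial^{p-2}\colon\ \Sym^{(p-1)q}V\to\Sym^qV\to K.
\]

Next we show that the multiplication $\mu\colon V^{\otimes q}\to\Sym^qV$ splits after tensoring with~$\St$. We do this over $\mathrm{SL}_2$, using good filtrations~\cite[II.4]{Jan}. The module $V^{\otimes q}$ has a good filtration with top quotient $\Sym^qV$, so $N=\ker\mu$ has one too. By the tensor identity, $(\Sym^qV)^\vee\otimes\St$ is induced from a representation of a Borel subgroup whose weights are all at least $-q+(q-1)=-1$. Line bundles of such degrees on $\mathbb P^1$ have no~$H^1$, so this module also has a good filtration. Tensor products of such modules again have good filtrations, and so have no higher cohomology. Therefore
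\[
\Ext^1_{\mathrm{SL}_2}(\Sym^qV\otimes\St,\,N\otimes\St)=H^1\big(\mathrm{SL}_2,\,(\Sym^qV)^\vee\otimes\St\otimes N\otimes\St\big)=0,
\]
and $\mu\otimes\St$ splits.

Since $\lambda_q\mu=\lambda_1^{\otimes q}$, the map $\lambda_q\otimes\St$ factors through $\lambda_1^{\otimes q}\otimes\St$. Applying this to one factor at a time, we see that $\lambda_q^{\otimes p}\otimes\St$ factors through $\lambda_1^{\otimes pq}\otimes\St$. But $\lambda_1^{\otimes(pq-1)}$ factors through the free module $\Sym^{pq-1}V$. Hence $\lambda_q^{\otimes p}\otimes\St=0$ in $\stab(KH)$.

Finally, the hypothesis says that $F(\eta)\circ f^\vee=0$. So $f^\vee\colon Y^\vee\to\unit$ factors through $F(\lambda_q)$, and $(f^\vee)^{\otimes p}\otimes F(\St)=0$. It remains to dualize.
\end{proof}

\begin{Thm}\label{Thm:local}
Let $\cP$ be a prime of $R$ and let $f\colon R\to M$ be a map of $R$-modules whose class dies in $\pi_0(\kappa(\cP)\otimes_RM)$. If $\cP$ has infinite height then $f^{\otimes p}$ vanishes at~$\cP$. Otherwise $f$ itself vanishes at~$\cP$.
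\end{Thm}

\begin{proof}
By Lemma~\ref{Lem:transfer} we may assume that $R=E$ and $\cP=0$. At finite height, including height zero, $\kappa(\cP)$ is a weak ring centered at~$0$, and Lemma~\ref{Lem:center}\,(c) concludes. So let $R=\cE(K)$ with $K$ of characteristic~$p$, and write $\kappa=\kappa(K)$. As $M$ is a filtered colimit of perfect modules, we may assume that $M$ is perfect.

\smallskip
\emph{Finite levels.} Let $H=\Spec(K\otimes\cO_s)$, with $\tau=T_{s+1}$ and $q=p^s$. Since $H$ is unipotent, taking cochains is a tensor functor from finite-dimensional representations to perfect $K\otimes C(\cO_s)$-modules. Free modules die when $y_0$ is inverted. We get a tensor-triangulated functor $F\colon\stab(KH)\to\Perf(\cE_s(K))$.

The retraction $\cO_s\to\cO_0$ is dual to the inclusion of $K[\partial]/\partial^p$ in~$KH$. By Shapiro's lemma, the cochains of $\St$ are therefore $K\otimes C(\cO_0)$, as a module under $K\otimes C(\cO_s)$. After inverting $y_0$ this is~$\kappa$. Passing further to $\cE_s(K)$ completes the homotopy ring at $(y_1,\dots,y_s)$, which does not change~$\kappa$. So $F(\eta)$ is the map of $\cE_s(K)$-modules $\cE_s(K)\to\kappa$.

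Put $f_s=r_s^*f$. Since $r_0$ factors through~$r_s$, the hypothesis gives $f_s\otimes F(\eta)=0$. By Lemma~\ref{Lem:St},
\begin{equation}\label{eq:level}
\kappa\otimes_{\cE_s(K)}f_s^{\otimes p}=0\quad\text{as a map of $\cE_s(K)$-modules, for every~$s$.}
\end{equation}

\smallskip
\emph{Passage to the limit.} The functors $r_s^*$ are not monoidal, so we cannot simply take a limit in~\eqref{eq:level}. We put them in a family instead. Let $A$ be the ring of eventually constant sequences $(a_s)_{s\geq0}$ in~$K$. It has evaluation maps $A\to K$ at each $s\leq\infty$. Let $\varepsilon_l\in A$ be the idempotent which is $1$ at $s$ exactly when $l\leq s+1$. The assignment $T_l\mapsto\varepsilon_lT_l$ is a graded Hopf endomorphism of $A\otimes\cO^\flat$ which fixes~$T_1$. It induces an associative map
\[
\sigma\colon\cE(K)\to\cE(A),
\]
whose evaluation at $s<\infty$ is $\iota_sr_s$ and whose evaluation at $\infty$ is the identity.

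Let $Z$ be a perfect $\cE(K)$-module. Using the original tensor product over $\cE(A)$, form the map of perfect $\kappa(A)$-modules
\[
\psi=r_0^*\big((\sigma^*f)^{\otimes p}\otimes\sigma^*Z\big).
\]
The evaluations $\cE(A)\to\cE(K)$ and the $\iota_s$ are commutative maps, compatible with the residue maps. So the evaluations of $\psi$ are
\[
\psi_s=\kappa\otimes_{\cE_s(K)}\big(f_s^{\otimes p}\otimes r_s^*Z\big)
\qquad\text{and}\qquad
\psi_\infty=\kappa\otimes_{\cE(K)}\big(f^{\otimes p}\otimes Z\big).
\]
The ring $\kappa(A)=\kappa\otimes_KA$ is the filtered colimit of the $\kappa(A_N)$, where $A_N$ consists of the sequences which are constant from $N$ on. Thus $\psi$ is defined over some $\kappa(A_N)$, and $\psi_\infty\cong\psi_N$. By~\eqref{eq:level}, $\psi_\infty$ is zero on homotopy groups.

\smallskip
\emph{Conclusion.} Regard $\kappa$ as an $\cE(K)$-module through its right action. Since $Z$ was arbitrary, we have shown that $\hat\kappa\otimes\hat f^{\otimes p}=0$. By flatness, the finitely presented modules killed by $\hat\kappa\otimes-$ form a Serre $\otimes$-ideal, and it contains the image of $\hat f^{\otimes p}$. By Proposition~\ref{Prop:closed}\,(a) it contains no nonzero~$\hat X$. So it dies in $\bA_0$ by Remark~\ref{Rem:recall}\,(4). Hence $f^{\otimes p}$ vanishes at~$0$.
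\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}\,{\rm(b)}]
Suppose that $f\colon R\to M$ is not $\otimes$-nilpotent. Let $M^{\otimes\infty}$ be the colimit of the sequence $R\to M\to M^{\otimes2}\to\cdots$ obtained by tensoring with~$f$, and let $f_\infty\colon R\to M^{\otimes\infty}$ be the resulting map. Then $f_\infty^{\otimes m}$ is the colimit of the $f^{\otimes mn}$, so it is nonzero because $R$ is compact. By Remark~\ref{Rem:recall}\,(2) there is a prime $\cP$ at which $f_\infty$ does not vanish. Since $f_\infty$ factors through every $f^{\otimes n}$, no tensor power of $f$ vanishes at~$\cP$. By Theorem~\ref{Thm:local}, no tensor power of $f$ is killed by~$\kappa(\cP)$.
\end{proof}

The two familiar companions of the Nilpotence Theorem follow.

\begin{Cor}
Let $R$ be a commutative ring spectrum.
\begin{enumerate}[\rm(a)]
\item Let $B$ be a homotopy associative $R$-algebra. A homogeneous element of $\pi_*B$ which dies in $\pi_*(\kappa(\cP)\otimes_RB)$ for every $\cP$ is nilpotent. In particular, $B=0$ if all the $\kappa(\cP)\otimes_RB$ are zero.
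\item Let $X,Y\in\Perf(R)$. Then $Y$ lies in the thick subcategory generated by $X$ if and only if every associative map from $R$ to a standard field which kills $X$ also kills~$Y$.
\end{enumerate}
\end{Cor}

\begin{proof}
For~(a), apply Theorem~\ref{Thm:main}\,(b) to a shift of $B$ and multiply. In~(b) the condition is clearly necessary. By Theorem~\ref{Thm:main}\,(a), it implies that every prime containing $X$ contains~$Y$, which is sufficient by~\cite{Bal05}.
\end{proof}

\section{Examples}

We first return to genuine $\pi$-points.

\begin{proof}[Proof of Theorem~\ref{Thm:pi}]
By Remark~\ref{Rem:recall}\,(2) it suffices to show that $f^{\otimes p}$ vanishes at each prime $\cP$ of $\stab(kG)$. By~\cite{FP07,BIKP}, $\cP$ is the kernel of a $\pi$-point over an algebraically closed field~$K$. By~\cite[Prop.\,4.2]{FP05}, we may take it to factor through a subgroup scheme $H\subseteq G_K$ which is a product of an elementary abelian $p$-group and a Frobenius kernel of~$\Ga$. In particular $\cO(H)$ is generated by its space $\mathfrak a$ of primitives. Among the subgroup schemes with this last property which carry a $\pi$-point over $K$ with kernel~$\cP$, choose $H$ of minimal order~$p^n$.

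Then $\dim\mathfrak a=n$, and $KH$ is a truncated polynomial algebra whose radical $J$ satisfies $J/J^2=\mathfrak a^\vee$. Up to equivalence, a $\pi$-point of $H$ depends only on the line that it spans in $J/J^2$; see~\cite[Prop.\,2.2]{FP05}. So ours is given by a hyperplane $\mathfrak h\subset\mathfrak a$. This hyperplane contains no nonzero Frobenius-stable subspace~$\mathfrak b$, for otherwise the subgroup scheme defined by $\mathfrak b$ would contradict minimality.

The conditions $\tau^{p^i}\in\mathfrak h$ for $0\leq i\leq n-2$ have codimension at most one each, so they have a common nonzero solution $\tau\in\mathfrak a$. If $\tau,\tau^p,\dots,\tau^{p^{n-1}}$ were linearly dependent, the first $n-1$ of them would span a nonzero Frobenius-stable subspace of~$\mathfrak h$. So they form a basis of~$\mathfrak a$, and the first $n-1$ span~$\mathfrak h$. Thus $\tau$ embeds $H$ in~$\Ga$, and our $\pi$-point is equivalent to the one of Notation~\ref{Not:St}, with $q=p^{n-1}$.

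Let $\cQ$ be the kernel of that $\pi$-point in $\stab(KH)$ and let $f'$ be the image of $f$ in $\Stab(KH)$. By hypothesis $f'\otimes\eta=0$. By compactness $f'$ factors through a map $f''$ with finite-dimensional target such that $f''\otimes\eta=0$. Lemma~\ref{Lem:St} gives $(f'')^{\otimes p}\otimes\St=0$. Since $\partial$ acts by zero on~$\St$, we have $\St\notin\cQ$. By Remark~\ref{Rem:recall}\,(1), the map $(f'')^{\otimes p}$ vanishes at~$\cQ$. By Lemma~\ref{Lem:transfer}, $f^{\otimes p}$ vanishes at~$\cP$.
\end{proof}

The next two examples show that the form of Theorem~\ref{Thm:main} is forced.

\begin{Exa}
The third kind of standard field cannot be dispensed with. Let $p$ be odd and $R=\Fp^{tC_p}$. Then $K_0(\Perf R)=\mathbb Z/p$, generated by the unit. If $\pi_*\kappa$ is a graded skew field then $K_0(\Perf\kappa)$ is $\mathbb Z$ or $\mathbb Z/2$, again generated by the unit. So there is no associative map $R\to\kappa$. For $p=2$, on the other hand, $\pi_*K^{tC_2}$ is a graded field. Hence every prime of a $2$-local commutative ring spectrum is the kernel of an associative map to a graded field.
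\end{Exa}

\begin{Exa}
The residue maps cannot be made commutative. Take $R=\cE(K)$ and $\cP=0$. A map to a standard field with kernel $0$ must send $y_1$ to a non-unit, hence to zero. A commutative map would then also kill the unit $y_0=Q^0y_1$.
\end{Exa}

\begin{Exa}
Let $G$ be a finite group and $R$ a commutative algebra in genuine $G$-spectra. The geometric fixed points $\Phi^H\colon\Mod(R)\to\Mod(\Phi^HR)$ are monoidal, preserve colimits and are jointly conservative. A map $f\colon R\to M$ is $\otimes$-nilpotent exactly when $M^{\otimes\infty}=0$. So $f$ is $\otimes$-nilpotent as soon as all the $\Phi^Hf$ are. By Theorem~\ref{Thm:main}, the functors $\kappa(\cP)\otimes_{\Phi^HR}\Phi^H(-)$ therefore detect nilpotence, where $H$ runs through the subgroups of $G$ and $\cP$ through the primes of~$\Phi^HR$.
\end{Exa}

\begin{Rem}
Our proof builds a commutative ring spectrum one cell at a time, so it reaches categories which are not generated by their unit only through functors like those of the last example. We do not know whether the standard fields suffice for all the Schur-finite categories of~\cite{BN}.
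\end{Rem}

\end{document}
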